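# Nonlocal diffuse approximations of the Willmore functional: Γ-convergence for general kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the diffuse Willmore energies obtained by squaring the $L^2$-gradient of the Ising-type perimeter approximations of Alberti and Bellettini. For every even probability kernel with finite second moment, and in every dimension, the sum of diffuse perimeter and diffuse Willmore energy Γ-converges at $C^2$ sets. The limit is an anisotropic perimeter plus an explicit anisotropic Willmore functional. The lower bound holds for all limit sets, whose reduced boundaries are shown to be $C^2$-rectifiable. The proof uses neither varifolds nor a monotonicity formula.

*Keywords:* Willmore functional, nonlocal phase-field model, Γ-convergence, anisotropic mean curvature.

## 1. Introduction

The Willmore functional $\int_\Gamma H^2\,d\mathcal H^{n-1}$ of a hypersurface $\Gamma\subset\mathbb R^n$ is the squared norm of the $L^2$-gradient of area. One may therefore try to approximate it by squaring the gradient of a diffuse perimeter. For the Van der Waals–Cahn–Hilliard energy this gives
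$$\frac1\varepsilon\int_\Omega\Big(-\varepsilon\Delta u+\frac1\varepsilon W'(u)\Big)^2dx,\tag{1.1}$$
a variant of a proposal of De Giorgi [13] that is due to Bellettini and Paolini [7], who proved the Γ-limsup estimate. For sequences of bounded diffuse perimeter, the lower bound was proved by Röger and Schätzle [22] for $n=2,3$, and very recently by Freguglia and Inversi [15] for all $n$. Both proofs use equipartition of energy and a monotonicity formula to produce an integral varifold, and then apply Schätzle's locality theorem [24].

Mean field theories of Ising systems lead instead to the nonlocal energies
$$\mathcal P_\varepsilon(u)=\frac1{4\varepsilon}\int_\Omega\int_\Omega J_\varepsilon(x-y)\big(u(x)-u(y)\big)^2dy\,dx+\frac1\varepsilon\int_\Omega W(u)\,dx,$$
where $J_\varepsilon=\varepsilon^{-n}J(\cdot/\varepsilon)$. Alberti and Bellettini [1, 2] proved that they Γ-converge to an anisotropic perimeter $\mathcal P(E)=\int_{\partial^*E}\Phi(\nu)\,d\mathcal H^{n-1}$. Here $\Phi(\nu)$ is the energy of an optimal profile $q_\nu$ in direction $\nu$. The corresponding diffuse mean curvature and Willmore energy are
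$$H_\varepsilon(x)=\frac1\varepsilon\Big(\int_\Omega J_\varepsilon(x-y)\big(u(x)-u(y)\big)dy+W'(u(x))\Big),\qquad \mathcal W_\varepsilon(u)=\frac1\varepsilon\int_\Omega H_\varepsilon^2\,dx .$$

Dabrock, Knüttel and Röger [12], see also [18], treated the gradient-free model of Amstutz and Van Goethem [4], in which the convolution is the resolvent $(\mathrm{Id}-\varepsilon^2\Delta)^{-1}$. They proved the Γ-limsup estimate, and a lower bound for sequences with an asymptotic expansion. They name the absence of suitable varifolds as an obstacle to a general lower bound, and they ask for a theory that covers other kernels. For fractional energies, Chan, Freguglia and Inversi [10] proved a Γ-limsup estimate.

In this paper we give such a theory. We show that $\mathcal P_\varepsilon+\mathcal W_\varepsilon$ Γ-converges at $C^2$ sets to $\mathcal P+\mathcal W$, where
$$\mathcal W(E)=\int_{\partial^*E}\frac{H_\Phi^2}{\|q_\nu'\|_{L^2(\mathbb R)}^2}\,d\mathcal H^{n-1}\tag{1.2}$$
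and $H_\Phi$ is the anisotropic mean curvature. The kernel need not be radial, monotone, continuous, compactly supported or positive near the origin. The lower bound assumes nothing on the limit set: second order rectifiability, which gives a meaning to (1.2), is part of the conclusion. The precise statement is Theorem 3.2. For radial kernels, (1.2) is a multiple of the Willmore functional. In Section 6 we deduce the lower bounds for the model of [12] and for (1.1).

No substitute for equipartition or for the monotonicity formula is known to us in this generality. We use the order structure of the problem instead. For each level $s\in(-1,1)$ we record the height at which the phase field last crosses $s$ on a vertical line, below some ceiling. These heights form a subsolution of a monotone integral equation, however many layers lie underneath. The main difficulty is that thin filaments could transmit a force through the ceiling. We exclude this by estimating their shadows in all directions. In the limit we obtain a $BV$ subsolution of a prescribed anisotropic curvature equation, for which we prove rectifiability and locality directly.

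Several ingredients have precedents. Passing to inverse functions is the device of [1] for the profile problem. Upper height functions of varifolds were used by Schätzle [23]. Projections replace the monotonicity formula, in a different way, in work of De Philippis and Pigati [14] that builds on ideas of Almgren. Second order rectifiability and locality for varifolds are due to Schätzle [24] and Menne [21]; see Kolasiński and Santilli [19] for bounded anisotropic mean curvature. For regular kernels, the Hessian of $\Phi$ and a direction-dependent mobility appear in the study of interface motion [6, 17].

We do not prove that the energy measures have integer multiplicity, and at non-smooth sets we only bound the Γ-limit from below.

**Preliminaries 1.1.** Let $n\ge2$, $m=n-1$, and let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. We write $x=(y,z)$ and $\xi=(\xi',\xi_n)$ in $\mathbb R^m\times\mathbb R$. Balls are denoted by $B_r$ in $\mathbb R^n$ and by $D_r$ in $\mathbb R^m$. We set $I=(-1,1)$, and $T$ is the projection of $\mathbb R$ onto $[-1,1]$. The parameter $\varepsilon$ tends to zero along a sequence.

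The reduced boundary of $E$ in $\Omega$ is $\partial^*E$, with inner normal $\nu$. A measure $\lambda$ has Lebesgue density $\lambda^a$ and singular part $\lambda^s$. For $w\in BV$ we write $Dw=\nabla w+D^sw$. Standard facts on $BV$ functions are taken from [3].

**Assumption 1.2 (on the kernel and the potential).** The kernel $J\in L^1(\mathbb R^n)$ is even and nonnegative, with $\int J=1$ and $\int J|\xi|^2<\infty$. The potential $W\in C^3(\mathbb R)$ is nonnegative and vanishes exactly at $\pm1$. Moreover, for some $c>0$,
$$1+W''>0\ \text{ on }[-1,1],\qquad W'(r)\operatorname{sgn}r\ge c(|r|-1)\ \text{ for }|r|\ge1 .$$

We set
$$f(r)=r+W'(r),\qquad g_\varepsilon(u)=f(u)-J_\varepsilon*u .$$
Then $T\circ f=f\circ T$. We fix $\gamma,s_0\in(0,1)$ such that $f'\ge\gamma$ on $[-1,1]$ and $f'(s)\ge1+\gamma$ for $s_0\le|s|\le1$. We often use that $\int_{|\xi|>\delta/\varepsilon}J=O(\varepsilon^2)$ for fixed $\delta>0$.

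## 2. Planar transitions: Optimal profiles and surface tension

For $p\in\mathbb R^n\setminus\{0\}$, let $J_p\in L^1(\mathbb R)$ be the density of the image of $J\,d\xi$ under $\xi\mapsto p\cdot\xi$. It depends continuously on $p$ in $L^1$. Set
$$\mathcal E_p(w)=\int_{\mathbb R}\Big(W(w(z))+\frac14\int J(\xi)\big(w(z+p\cdot\xi)-w(z)\big)^2d\xi\Big)dz .$$

**Theorem 2.1 (Optimal profiles).** There is exactly one nondecreasing function $q_p$ with
$$f(q_p)=J_p*q_p,\qquad q_p(0)=0,\qquad q_p(\pm\infty)=\pm1,\tag{2.1}$$
and it minimizes $\mathcal E_p$ among functions with these limits. The map $(p,z)\mapsto q_p(z)$ is $C^1$, we have $q_p'>0$, and locally uniformly in $p$
$$|q_p-\operatorname{sgn}|+q_p'\le C(1+|z|)^{-2},\qquad|\nabla_pq_p|\le C(1+|z|)^{-1}.\tag{2.2}$$
The map $p\mapsto q_p$ is differentiable with respect to the $H^1$ norm. The kernel of the self-adjoint operator $L_pw=f'(q_p)w-J_p*w$ on $L^2(\mathbb R)$ is spanned by $q_p'$.

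With $Z_p=q_p^{-1}$ we define, for $s,t\in I$,
$$X_p(s,t,\xi)=p\cdot\xi+Z_p(s)-Z_p(t),\qquad S_p=\operatorname{sgn}X_p .$$
Then (2.1) takes the form
$$\frac12\int_IS_p\,dt=q_p\big(Z_p(s)+p\cdot\xi\big),\qquad f(s)=\frac12\iint J\,S_p\,dt\,d\xi .\tag{2.3}$$

*Proof.* By [1], $\mathcal E_p$ has a nondecreasing minimizer. Its Euler–Lagrange equation shows that it is continuous, so a translate solves (2.1). Now let $q$ be any nondecreasing solution of (2.1).

*Regularity.* Split $J_p=J^1+J^2$ with $J^1\in C_c^\infty$ and $\|J^2\|_1\le\gamma/2$. The same $J^1$ works for nearby $p$. Taking difference quotients in (2.1) and absorbing the $J^2$ term shows that $q$ is Lipschitz. Hence $f'(q)q'=J_p*q'$, and $q'$ is continuous. The same absorption shows that $w\in L^2$ and $L_pw\in H^1$ imply $w\in H^1$. In particular $q'\in H^1$. These bounds are locally uniform in $p$. The zero set of $q'$ is invariant under translations by $\operatorname{supp}J_p$, which generates $\mathbb R$. Thus $q'>0$.

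*Decay.* The function $\varrho=(R+|z|)^{-1}$ satisfies $\varrho(z+t)\le(1+|t|/R)\varrho(z)$. For large $R$ and $k=1,2$ we therefore have $J_p*\varrho^k\le(1+\gamma/2)\varrho^k$. Since $\{|q|<s_0\}$ is bounded, iteration gives for every bounded $w\ge0$
$$(1+\gamma)w\le J_p*w+C\varrho^k\ \text{ on }\{|q|\ge s_0\}\quad\Longrightarrow\quad w\le C'\varrho^k .\tag{2.4}$$
This applies with $k=2$ to $q'$. It also applies to $|q-\operatorname{sgn}|$, because $|J_p*\operatorname{sgn}-\operatorname{sgn}|\le C\varrho^2$. For minimizers the constants are locally uniform, as $\int W(q)\le\mathcal E_p(\operatorname{sgn})\le C|p|$.

*Uniqueness.* Two solutions $q,\tilde q$ have inverses $Z,\tilde Z\in L^1(I)$. Subtract their equations (2.3), multiply by $(Z-\tilde Z)(s)$, integrate and symmetrize. This gives $\iiint J(S-\tilde S)(X-\tilde X)=0$, so $S=\tilde S$ almost everywhere on $\{J>0\}$. By (2.3), every element of $\operatorname{supp}J_p$ is then a period of $z\mapsto\tilde Z(q(z))-z$. Hence $q=\tilde q$.

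*The linearization.* Put $d\mathfrak m=J(\xi)q'(z)q'(z+p\cdot\xi)\,dz\,d\xi$ and $\delta\theta=\theta(z+p\cdot\xi)-\theta(z)$. For $\theta q'\in L^2$, the equation $L_pq'=0$ gives
$$\langle L_p(\theta q'),\theta q'\rangle=\frac12\int(\delta\theta)^2d\mathfrak m ,\tag{2.5}$$
which identifies the kernel. As in [5, 12], $L_p/f'(q)$ is a compact perturbation of the invertible operator $w\mapsto w-J_p*w/\max\{f'(q),1+\gamma\}$. Therefore $L_p$ is an isomorphism from $\{w\in H^1:w(0)=0\}$ onto $H^1\cap\{q'\}^\perp$.

*Dependence on $p$.* Let $\tilde p\to p$. By compactness and uniqueness, $q_{\tilde p}\to q_p$ in $W^{1,\infty}$. The difference $w=q_{\tilde p}-q_p$ thus satisfies, in $H^1$,
$$L_pw+o(\|w\|_{H^1})=(J_{\tilde p}-J_p)*q_p=(\tilde p-p)\cdot\int J\,\xi\,q_p'(\cdot+p\cdot\xi)\,d\xi+o(|\tilde p-p|).$$
So $\nabla_pq_p$ exists in $H^1$. It vanishes at $z=0$ and solves $L_p\nabla_pq_p=\int J\xi\,q_p'(\cdot+p\cdot\xi)\,d\xi$. It is locally bounded in $H^1$ and, by uniqueness, weakly continuous in $p$. Hence it is continuous in $(p,z)$. Its decay follows from (2.4) with $k=1$. ∎

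For a symmetric matrix $M$ we set
$$R_{p,M}(z)=\int J(\xi)\Big(\tfrac12(M\xi\cdot\xi)\,q_p'+M\xi\cdot\nabla_pq_p\Big)(z+p\cdot\xi)\,d\xi .$$

**Proposition 2.2 (Surface tension).** The function $\Phi(p)=\mathcal E_p(q_p)$ is even, one-homogeneous and $C^2$ on $\mathbb R^n\setminus\{0\}$, with
$$D\Phi(p)=\frac14\iiint J\,\xi\,S_p\,ds\,dt\,d\xi,\qquad D^2\Phi(p):M=\int R_{p,M}\,q_p'\,dz .\tag{2.6}$$
Moreover, $D^2\Phi(p)e\cdot e>0$ unless $e$ is parallel to $p$.

*Proof.* Evenness and homogeneity follow from $q_{tp}(z)=q_p(z/|t|)$. Since $q=q_p$ is a critical point, only the explicit dependence of $\mathcal E_p$ on $p$ contributes to $D\Phi$. Substituting $(z,\xi)\to(z+p\cdot\xi,-\xi)$ we find
$$D\Phi(p)=\frac12\iint J\,\xi\,q(z+p\cdot\xi)\,q'(z)\,dz\,d\xi .$$
By (2.3) this is the first formula. Differentiate in direction $e$, integrate by parts in $z$ and use the same substitution. With $\theta=e\cdot\nabla_pq/q'$ we obtain
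$$D^2\Phi(p)e\cdot e=\int R_{p,e\otimes e}\,q'=\frac12\int\big((e\cdot\xi)^2+(e\cdot\xi)\,\delta\theta\big)\,d\mathfrak m .$$
This is continuous in $p$, and gives the second formula by linearity.

Testing the equation for $\theta q'$ with $\theta q'$ and using (2.5) yields $\int(\delta\theta)^2d\mathfrak m=-\int(e\cdot\xi)\,\delta\theta\,d\mathfrak m$. Thus
$$D^2\Phi(p)e\cdot e=\frac12\int(e\cdot\xi+\delta\theta)^2d\mathfrak m .$$
If this vanishes, then $e\cdot\xi$ is a function of $p\cdot\xi$ on a set of positive measure, so $e$ is parallel to $p$. ∎

For $P\in\mathbb R^m$ let $A(P)=\nabla_P\,\Phi(P,-1)$. This field is bounded and $C^1$, and $DA$ is positive definite. For $P_0$ in a bounded set, any $P$, and $\kappa=\min\{1,|P-P_0|\}$, it follows that
$$|A(P)-A(P_0)|\le C\kappa,\qquad\big(A(P)-A(P_0)\big)\cdot(P-P_0)\ge c\,\kappa\,|P-P_0| .\tag{2.7}$$

## 3. The Γ-limit and the Γ-limsup estimate

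**Definition 3.1.** We call $\partial^*E$ *$C^2$-rectifiable* if countably many $C^2$ hypersurfaces cover $\mathcal H^{n-1}$-almost all of it. On such a hypersurface $\{d=0\}$, with $\nabla d$ a positive multiple of $\nu$, we set $H_\Phi=-\operatorname{div}D\Phi(\nabla d)$. We then define $\mathcal W(E)$ by (1.2).

Up to null sets, $H_\Phi$ is independent of the covering, because two $C^2$ functions have the same first and second derivatives almost everywhere on the set where they agree. For $d=\phi(y)-z$ we have $H_\Phi=-\operatorname{div}A(\nabla\phi)$.

By [1, 2], sequences with bounded $\mathcal P_\varepsilon$ are precompact in $L^1(\Omega)$. Their limits are of the form $2\mathbf 1_E-1$ with $E$ of finite perimeter, and $\mathcal P(E)\le\liminf\mathcal P_\varepsilon(u_\varepsilon)$ along convergent sequences.

**Theorem 3.2 (Γ-convergence).** Let Assumption 1.2 hold.

1. If $u_\varepsilon\to2\mathbf 1_E-1$ in $L^1(\Omega)$ and $\mathcal P_\varepsilon(u_\varepsilon)+\mathcal W_\varepsilon(u_\varepsilon)\le C$, then $\partial^*E$ is $C^2$-rectifiable and
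$$\mathcal W(E)\le\liminf_{\varepsilon\to0}\mathcal W_\varepsilon(u_\varepsilon).$$
2. If $E\Subset\Omega$ has $C^2$ boundary, there are $u_\varepsilon\to2\mathbf 1_E-1$ in $L^1(\Omega)$ with $\mathcal P_\varepsilon(u_\varepsilon)\to\mathcal P(E)$ and $\mathcal W_\varepsilon(u_\varepsilon)\to\mathcal W(E)$.

In particular, $\mathcal P_\varepsilon+\mathcal W_\varepsilon$ Γ-converges in $L^1(\Omega)$ to $\mathcal P+\mathcal W$ at every set as in (2).

Part (1) is proved in Sections 4 and 5. For part (2) we use a profile with a first order corrector, as in [12].

*Proof of (2).* Let $\Gamma=\partial E$, let $d$ be the signed distance, positive in $E$, and let $\Pi$ be the projection onto $\Gamma$. Choose $\delta$ such that $d$ is $C^2$ on $\{|d|\le3\delta\}\subset\Omega$. For $u_1\in C_c(\Gamma\times\mathbb R)$ set
$$u_\varepsilon=q_{\nabla d}(d/\varepsilon)+\varepsilon u_1(\Pi,d/\varepsilon)\ \text{ in }\{|d|<2\delta\},\qquad u_\varepsilon=\operatorname{sgn}d\ \text{ elsewhere in }\mathbb R^n .$$
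Then $\varepsilon H_\varepsilon=g_\varepsilon(u_\varepsilon)+O(\varepsilon^2)$ in $\Omega$. By (2.2), $H_\varepsilon=O(\varepsilon)$ in $\{|d|\ge\delta\}$, so this region does not contribute to the limit.

In $\{|d|<\delta\}$ write $x=\bar x+\varepsilon z\nu$ with $\bar x\in\Gamma$, and let $M=D^2d(\bar x)$. The part $|\varepsilon\xi|\ge\delta$ of the convolution changes $H_\varepsilon$ by $O(\varepsilon)$. For $|\varepsilon\xi|<\delta$ put $\nu^+=\nabla d(x+\varepsilon\xi)$ and $z^+=d(x+\varepsilon\xi)/\varepsilon$. Then
$$\frac{\nu^+-\nu}\varepsilon\to M\xi,\qquad\frac{z^+-z-\nu\cdot\xi}\varepsilon\to\frac12M\xi\cdot\xi,$$
with bounds $C|\xi|$ and $C|\xi|^2$. By (2.2),
$$\frac{|q_{\nu^+}(z^+)-q_\nu(z+\nu\cdot\xi)|}\varepsilon\le\frac{C(1+|\xi|^2)}{1+|z|}+\frac1\varepsilon\int_{|t|\le C\varepsilon|\xi|^2}q_\nu'(z+\nu\cdot\xi+t)\,dt .$$
The right-hand side has norm at most $C(1+|\xi|^2)$ in $L^2(\Gamma\times\mathbb R)$. For fixed $\xi$ it is at most $C_\xi/(1+|z|)$. Applying dominated convergence first in $(\bar x,z)$ and then in $\xi$, we get
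$$H_\varepsilon\mathbf 1_{\{|\varepsilon z|<\delta\}}\to L_\nu u_1-R_{\nu,M}\quad\text{in }L^2(\Gamma\times\mathbb R).$$
So $\mathcal W_\varepsilon(u_\varepsilon)\to\|L_\nu u_1-R_{\nu,M}\|^2$. The infimum over $u_1$ is the squared norm of the fibrewise projection of $R_{\nu,M}$ onto $\ker L_\nu=\mathbb Rq_\nu'$. By (2.6) it equals $\mathcal W(E)$.

Dominated convergence also gives $\mathcal P_\varepsilon(u_\varepsilon)\to\mathcal P(E)$, since (2.2) implies $\varepsilon^{-1}\|u_\varepsilon(\cdot+\varepsilon\xi)-u_\varepsilon\|_2^2\le C(1+|\xi|)$. A diagonal argument concludes the proof. ∎

## 4. Height functions of a phase field

### 4.1. Localization and regularization

We will prove the following local statement.

**Theorem 4.1 (Local lower bound).** Let $\Omega$ be any bounded open set. Let $u_\varepsilon:\mathbb R^n\to\mathbb R$ satisfy $u_\varepsilon\to2\mathbf 1_E-1$ in $L^1(\Omega)$ and
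$$\int_\Omega W(Tu_\varepsilon)\le C\varepsilon,\qquad\|g_\varepsilon(u_\varepsilon)\|_{L^2(\Omega)}+\|u_\varepsilon-Tu_\varepsilon\|_{L^2(\mathbb R^n)}\le C\varepsilon^{3/2}.$$
Then $E$ has locally finite perimeter in $\Omega$, $\partial^*E$ is $C^2$-rectifiable, and
$$\mathcal W(E)\le\liminf_{\varepsilon\to0}\varepsilon^{-3}\int_\Omega g_\varepsilon(u_\varepsilon)^2 .$$
This remains true if $f$ is modified outside $[-1,1]$, as long as $T\circ f=f\circ T$.

*Theorem 4.1 implies Theorem 3.2(1).* By the growth of $W$, the functions $u_\varepsilon$ are bounded in $L^2(\Omega)$. Test $\varepsilon H_\varepsilon$ with $u_\varepsilon-Tu_\varepsilon$. The nonlocal term is nonnegative, so $c\|u_\varepsilon-Tu_\varepsilon\|_2\le\|\varepsilon H_\varepsilon\|_2\le C\varepsilon^{3/2}$. Extend $u_\varepsilon$ by zero. Then $g_\varepsilon(u_\varepsilon)=\varepsilon H_\varepsilon+O(\varepsilon^2)$ in $L^2_{\rm loc}(\Omega)$, and we apply Theorem 4.1 on subdomains exhausting $\Omega$. ∎

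Until the end of Section 5 we assume the hypotheses of Theorem 4.1. For Lipschitz functions $V$ we set $\mu_\varepsilon[V]=(|\nabla V|+\varepsilon^{-1}W(V))\,dx$.

**Lemma 4.2 (Regularization).** There are $v_\varepsilon:\mathbb R^n\to[-1,1]$ with $|\nabla v_\varepsilon|\le C(J,W)/\varepsilon$ and the following properties.

1. On $\{|v_\varepsilon|<1\}$, the function $v_\varepsilon$ is $C^1$ and
$$f'(v_\varepsilon)\,\varepsilon\nabla v_\varepsilon=J_\varepsilon*(\varepsilon\nabla v_\varepsilon)+\rho_\varepsilon .\tag{4.1}$$
The functions $v_\varepsilon-u_\varepsilon$, $f(v_\varepsilon)-f(u_\varepsilon)$, $g_\varepsilon(v_\varepsilon)$ and $\rho_\varepsilon$ are $O(\varepsilon^{3/2})$ in $L^2_{\rm loc}(\Omega)$.
2. The measures $\mu_\varepsilon=\mu_\varepsilon[v_\varepsilon]$ are locally bounded in $\Omega$.
3. If $O'\Subset O\Subset\Omega$ and $v_\varepsilon\le-s_0$ in $O\setminus F_\varepsilon$, then $\mu_\varepsilon(O'\setminus F_\varepsilon)\le C(J,W)\operatorname{Per}(F_\varepsilon)+o(1)$.

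*Proof.* We drop the index of $u_\varepsilon$ and $v_\varepsilon$. Split $J=J^1+J^2$ with $J^1\in C_c^\infty$ and $\|J^2\|_1\le\gamma/2$. By the contraction principle there is $v:\mathbb R^n\to[-1,1]$ with
$$f(v)=T\big(J^2_\varepsilon*v+J^1_\varepsilon*Tu\big).$$
Difference quotients give the Lipschitz bound. Differentiation gives (4.1) with $\rho_\varepsilon=(\nabla J^1)_\varepsilon*(Tu-v)$. Also $|g_\varepsilon(v)|\le|J^1_\varepsilon|*|Tu-v|$. Since $f(Tu)=T(J_\varepsilon*u+g_\varepsilon(u))$, we have
$$\gamma|v-Tu|\le|J^2_\varepsilon|*|v-Tu|+J_\varepsilon*|u-Tu|+|g_\varepsilon(u)| .$$
Lemma A.1 bounds $v-Tu$. Together with $f(v)-f(u)=g_\varepsilon(v)-g_\varepsilon(u)+J_\varepsilon*(v-u)$, this proves (1).

It follows that $\int W(v)\le C\varepsilon$ locally. By (4.1), the function $w=\varepsilon|\nabla v|$ satisfies $(1+\gamma)w\le J_\varepsilon*w+|\rho_\varepsilon|+CW(v)$ almost everywhere. The $L^1$ case of Lemma A.1 gives (2).

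For (3) let $w=(1+v+\varepsilon|\nabla v|)\mathbf 1_{F_\varepsilon^c}$. In $O$ we have
$$(1+\gamma)w\le J_\varepsilon*w+C\,\mathbf 1_{F_\varepsilon^c}\,J_\varepsilon*\mathbf 1_{F_\varepsilon}+|g_\varepsilon(v)|+|\rho_\varepsilon| .$$
The second term has integral at most $C\varepsilon\operatorname{Per}(F_\varepsilon)$, and Lemma A.1 applies again. ∎

We pass to a subsequence that realizes the liminf, and along which, as Radon measures in $\Omega$,
$$\mu_\varepsilon\to\mu,\qquad\varepsilon^{-3}g_\varepsilon(u_\varepsilon)^2dx\to\alpha,\qquad\varepsilon^{-3}g_\varepsilon(v_\varepsilon)^2dx\to\tilde\alpha .$$
By lower semicontinuity, $2|D\mathbf 1_E|\le\mu$.

### 4.2. The upper height function

Let $D\subset\mathbb R^m$ be a ball and let $b<a$, with $\overline D\times[b,a]\subset\Omega$. We call $a$ the *ceiling*. A *majorant* is a function $V$ with $v_\varepsilon\le V\le1$ and $|\nabla V|\le C(J,W)/\varepsilon$. Define the envelope
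$$\tilde v_\varepsilon(y,z)=\max\Big\{V(y,a),\ \max_{z\le t\le a}v_\varepsilon(y,t)\Big\}\ \text{ for }z\le a,\qquad\tilde v_\varepsilon(y,z)=V(y,a)\ \text{ for }z\ge a .$$
It is $C/\varepsilon$-Lipschitz and nonincreasing in $z$. The height function $h_\varepsilon:\mathbb R^m\times I\to[-\infty,\infty]$ is defined by
$$h_\varepsilon(y,s)>z\iff\tilde v_\varepsilon(y,z)>s .$$
Thus $h_\varepsilon=+\infty$ exactly if $s<V(y,a)$. If $h_\varepsilon$ is finite, then $h_\varepsilon\le a$, and at the point $x_\varepsilon(y,s)=(y,h_\varepsilon(y,s))$ we have $v_\varepsilon=\tilde v_\varepsilon=s$. For Borel functions $F\ge0$,
$$\iint_{\{|h_\varepsilon|<\infty\}}F(x_\varepsilon)\,ds\,dy=\int F\,|\partial_z\tilde v_\varepsilon|\,dx .\tag{4.2}$$

Let $d\Sigma=J(\xi)\,dy\,ds\,dt\,d\xi$. For a function $\omega$ of $(y,s)$ we write $\omega^+=\omega(y+\varepsilon\xi',t)$. Set
$$S_\varepsilon=\operatorname{sgn}\big(h_\varepsilon^+-h_\varepsilon-\varepsilon\xi_n\big),\qquad\mathcal N(y,s)=\frac1\varepsilon\Big(f(s)-\frac12\iint J\,S_\varepsilon\,dt\,d\xi\Big),$$
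where $S_\varepsilon=0$ if $h_\varepsilon^+=h_\varepsilon=\pm\infty$. If $h_\varepsilon(y,s)$ is finite, then
$$\frac12\int_IS_\varepsilon\,dt=\tilde v_\varepsilon(x_\varepsilon+\varepsilon\xi).\tag{4.3}$$

Two forces act on the heights. The first is $G_\varepsilon=\varepsilon^{-1}g_\varepsilon(v_\varepsilon)(x_\varepsilon)\mathbf 1_{\{b<h_\varepsilon<\infty\}}$. By (4.2),
$$\iint_{D\times I}G_\varepsilon^2\le C\varepsilon^{-3}\int_{D\times(b,a)}g_\varepsilon(v_\varepsilon)^2 .\tag{4.4}$$
The second comes from the ceiling. Let $\operatorname{osc}_t(x)$ be the oscillation of $V$ on the vertical segment with centre $x$ and length $2t$. Identifying $\xi'$ with $(\xi',0)$, set
$$\beta_\varepsilon(x)=\frac{W(V(x))}\varepsilon+\frac1\varepsilon\int J(\xi)\Big(\big(V(x+\varepsilon\xi')-V(x)\big)^2+\operatorname{osc}_{\varepsilon|\xi|}(x)\operatorname{osc}_{\varepsilon|\xi|}(x+\varepsilon\xi')\Big)d\xi .$$
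We estimate differences and oscillations in $L^2$ by $2\varepsilon|\xi|\,\|\nabla V\|_2$, and use $\varepsilon|\nabla V|^2\le C|\nabla V|$. For bounded open sets $O'\Subset O$ this gives
$$\int_{O'}\beta_\varepsilon\,dx\le C(J,W)\,\mu_\varepsilon[V](O)+O(\varepsilon),\tag{4.5}$$
where the error accounts for $2\varepsilon|\xi|\ge\operatorname{dist}(O',\partial O)$.

**Lemma 4.3 (Subsolution property).** Let $0\le\chi\in C_c^2(D)$. Let $\omega:\mathbb R^m\times I\to[0,1]$ be measurable, with $\omega=1$ on $\{h_\varepsilon=+\infty\}$. Then
$$\iint\chi\omega\,\mathcal N\le\mathcal R:=\iint\chi\omega\,G_\varepsilon+\int\chi\,\beta_\varepsilon(y,a)\,dy+\frac2\varepsilon\iint_{\{h_\varepsilon\le b\}}\chi\omega+C\varepsilon\|D^2\chi\|_1 .$$

*Proof.* On $\{h_\varepsilon\le b\}$ we use $|\mathcal N|\le2/\varepsilon$.

On $\{b<h_\varepsilon<\infty\}$, formula (4.3) gives $\mathcal N=G_\varepsilon+\varepsilon^{-1}J_\varepsilon*(v_\varepsilon-\tilde v_\varepsilon)(x_\varepsilon)$. We have $v_\varepsilon\le\tilde v_\varepsilon$ below the ceiling and $v_\varepsilon\le V$ above it. The last term is therefore at most
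$$\frac1\varepsilon\int J(\xi)\,\mathbf 1_{\{h_\varepsilon>a-\varepsilon|\xi|\}}\operatorname{osc}_{\varepsilon|\xi|}(y+\varepsilon\xi',a)\,d\xi .$$
The levels $s$ with $a-\varepsilon|\xi|<h_\varepsilon<\infty$ form an interval of length at most $\operatorname{osc}_{\varepsilon|\xi|}(y,a)$. Integration in $s$ thus produces the last term of $\beta_\varepsilon$.

On $\{h_\varepsilon=+\infty\}$, write $V$ for $V(y,a)$. Then $\int_IS_\varepsilon\,dt=V^+-1$, and so
$$\varepsilon\int_{-1}^V\mathcal N\,ds=W(V)+\frac14\int J\Big((V-V^+)^2+(1+V)^2-(1+V^+)^2\Big)d\xi .$$
It remains to use that, since $J$ is even, every bounded $w=w(y)$ satisfies
$$\Big|\iint\chi\,J\,(w-w^+)\,d\xi\,dy\Big|\le C\varepsilon^2\|w\|_\infty\|D^2\chi\|_1 .\tag{4.6}$$
∎

**Corollary 4.4.** In the situation of Lemma 4.3, for every $p\ne0$,
$$\frac1{4\varepsilon}\int\chi\,(S_\varepsilon-S_p)(\omega^+-\omega)\,d\Sigma+\frac14\int(S_\varepsilon-S_p)\,\omega\,\xi'\cdot\nabla\chi\,d\Sigma\le\mathcal R+O(\varepsilon).\tag{4.7}$$
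Moreover, let $l>0$, $\chi\le1$ and $\Lambda=\int_D(1+\tilde v_\varepsilon(y,b))\,dy$. Then
$$\frac1{\varepsilon l}\int_b^{b+l}\!\!\int\chi\,W(\tilde v_\varepsilon)\,dy\,dz\le\Lambda^{1/2}\|G_\varepsilon\|_{L^2(D\times I)}+\int_D\beta_\varepsilon(y,a)\,dy+C\Big(\|\nabla\chi\|_\infty+\frac1l\Big)\Lambda+O(\varepsilon).\tag{4.8}$$
The errors depend only on $J$, $l$ and norms of $\chi$.

*Proof.* The involution $(y,s,t,\xi)\mapsto(y+\varepsilon\xi',t,s,-\xi)$ preserves $\Sigma$ and reverses the signs of $S_\varepsilon$ and $S_p$. For either of these functions $S$ we get
$$-\frac1{2\varepsilon}\int S\chi\omega\,d\Sigma=\frac1{4\varepsilon}\int S\big(\chi(\omega^+-\omega)+\omega(\chi^+-\chi)\big)d\Sigma .\tag{4.9}$$
Now (4.7) follows from (2.3), Lemma 4.3 and a Taylor expansion of $\chi$.

For (4.8) take $\omega=l^{-1}\int_b^{b+l}\omega_z\,dz$ with $\omega_z=\mathbf 1_{\{h_\varepsilon>z\}}$. The set $\{\omega>0\}\cap(D\times I)$ has measure $\Lambda$. Distinguishing whether $|h_\varepsilon^+-h_\varepsilon|$ exceeds $\varepsilon|\xi|$, we find
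$$S_\varepsilon(\omega^+-\omega)\ge|\omega^+-\omega|-2\varepsilon l^{-1}|\xi|\,\mathbf 1_{\{\omega^+\ne\omega\}} .\tag{4.10}$$
We have $|\omega^+-\omega|=l^{-1}\int_b^{b+l}|\omega_z^+-\omega_z|\,dz$. With $U=\tilde v_\varepsilon(\cdot,z)$,
$$\int_If\omega_z\,ds+\frac14\iint|\omega_z^+-\omega_z|\,ds\,dt=W(U)+\frac12U(U-U^+)\ge W(U)+\frac14\big(U^2-(U^+)^2\big).$$
Insert this into Lemma 4.3, using (4.9) for $S_\varepsilon$ and (4.6). The error from (4.10) is at most $C\Lambda/l+O(\varepsilon)$, because $\mathbf 1_{\{\omega^+\ne\omega\}}\le\mathbf 1_{\{\omega>0\}}+\mathbf 1_{\{\omega^+>0\}}$. The term with $\chi^+-\chi$ is at most $C\|\nabla\chi\|_\infty\Lambda+O(\varepsilon)$. ∎

### 4.3. A ceiling that carries almost no force

We do not know that $\mu$ is singular with respect to Lebesgue measure. With $V=v_\varepsilon$, estimate (4.5) therefore allows a force of order one per unit area of the ceiling, which is as large as the curvature we want to measure. The next result provides a better majorant.

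**Proposition 4.5.** For almost every $(y_0,a_0)\in\Omega\setminus E$, every $\eta>0$ and all sufficiently small $r$, there are majorants $V_\varepsilon$ and numbers $a_\varepsilon\in(a_0-r,a_0+r)$ such that
$$\limsup_{\varepsilon\to0}\int_{D_r(y_0)}\Big(\beta_\varepsilon(y,a_\varepsilon)+\mathbf 1_{\{V_\varepsilon(y,a_\varepsilon)>0\}}\Big)dy\le\eta\,|D_r| .$$

*Proof.* Take a point, which we move to the origin, where $E$ has density zero and $(\mu+\tilde\alpha)(B_r)=O(r^n)$. The relative isoperimetric inequality gives $|E\cap B_r|=O(r^{n+1})$. Fix a small $r$. For small $\varepsilon$, and with $C$ independent of $r$,
$$\mu_\varepsilon(B_{9r})+\varepsilon^{-3}\int_{B_{9r}}g_\varepsilon(v_\varepsilon)^2+\frac1r\int_{B_{9r}}(1+v_\varepsilon)\le Cr^n .\tag{4.11}$$
Fix $s_0<s_1<s_2<1$ and let $K_\varepsilon=\{v_\varepsilon\ge-s_1\}\cap\overline B_{4r}$.

*Step 1: Shadows of $K_\varepsilon$.* Choose any orthonormal coordinates. All bounds in this step are uniform in that choice. We use Section 4.2 with $V=v_\varepsilon$, $D=D_{6r}$ and $b=-5r$. By (4.5) there is a ceiling $a\in(4r,5r)$ with $\int_D\beta_\varepsilon(y,a)\,dy\le Cr^{n-1}$. The maximum on a vertical segment is bounded by the mean plus the variation, so (4.11) gives $\Lambda\le Cr^n$.

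Apply (4.8) and (4.4) with $l=r$ and $\chi=1$ on $D_{5r}$. We find $z\in(-5r,-4r)$ such that $U=\tilde v_\varepsilon(\cdot,z)$ satisfies
$$\frac1\varepsilon\int_{D_{5r}}W(U)\le Cr^{n-1},\qquad\int_{D_{5r}}(1+U)\le Cr^n .$$
Let $\Theta:[-1,1]\to[0,1]$ be Lipschitz, equal to $0$ on $[-1,-s_2]$ and to $1$ on $[-s_1,1]$. Since $|\nabla U|\le C/\varepsilon$, we have $|\nabla\Theta(U)|\le CW(U)/\varepsilon$. Multiply $\Theta(U)$ by a cut-off between $D_{4r}$ and $D_{5r}$. The resulting function $\zeta$ equals $1$ on the projection of $K_\varepsilon$, and $\int|\nabla\zeta|\le Cr^{n-1}$.

*Step 2: Covering.* Step 1 holds in every direction. For $n\ge3$, Lemma A.2 shows that $K_\varepsilon$ lies in a finite union of balls $F_\varepsilon$ with
$$\operatorname{Per}(F_\varepsilon)\le Cr^{(n-1)^2/(n-2)}=Cr^{n+\frac1{n-2}} .$$
For $n=2$ we may take $F_\varepsilon=\emptyset$. In both cases $\operatorname{Per}(F_\varepsilon)$ and $|F_\varepsilon|$ are bounded by a quantity $o(r^n)$ that does not depend on $\varepsilon$.

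*Step 3: The majorant.* Let $\theta$ be the mollification of $2\mathbf 1_{F_\varepsilon}-1$ at scale $c\varepsilon$, and put $V_\varepsilon=\max\{v_\varepsilon,\theta\}$. If $c=c(J,W)$ is small, the Lipschitz bound for $v_\varepsilon$ gives $\theta=1$ on $\{v_\varepsilon\ge-s_0\}\cap B_{3r}$. Moreover,
$$\mu_\varepsilon[\theta](\mathbb R^n)+\varepsilon^{-1}|F_\varepsilon\cap\{\theta<0\}|\le C\operatorname{Per}(F_\varepsilon).$$
In $B_{3r}$ we have $\{\theta<v_\varepsilon\}\subset\{\theta<0\}$, and the density of $\mu_\varepsilon$ is at most $C/\varepsilon$. With Lemma 4.2(3) we obtain
$$\mu_\varepsilon[V_\varepsilon](B_{2r})\le C\operatorname{Per}(F_\varepsilon)+o(1),\qquad|\{V_\varepsilon>0\}\cap B_{2r}|\le|\{\theta>0\}|\le2|F_\varepsilon| .$$
Return to the original coordinates, apply (4.5) to $V_\varepsilon$ on $D_r\times(-r,r)$, and choose $a_\varepsilon$ by averaging. ∎

## 5. The Γ-liminf estimate

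### 5.1. The limit of the height functions

Fix a ball $D$, numbers $b<b_1<a$, majorants $V_\varepsilon$ and ceilings $a_\varepsilon\to a$. Assume that $\overline D\times[b,\sup a_\varepsilon]\subset\Omega$ and that $\int_D\beta_\varepsilon(y,a_\varepsilon)\,dy$ is bounded.

By (4.8), $\varepsilon^{-1}\int W(\tilde v_\varepsilon)$ is bounded on $D'\times(b,a+1)$ for every $D'\Subset D$. By the Lipschitz bound, $T(2\tilde v_\varepsilon)$ is bounded in $BV$ there. Along a subsequence we thus have $\tilde v_\varepsilon\to\operatorname{sgn}(h(y)-z)$ in $L^1(D\times(b,a+1))$, with $h\in BV_{\rm loc}(D;[b,a+1])$. Equivalently, the truncations of $h_\varepsilon$ to $[b,a+1]$ converge to $h$ in $L^1(D\times I)$. We may also assume
$$\int_IG_\varepsilon\,ds\rightharpoonup G\ \text{ in }L^2(D),\qquad\beta_\varepsilon(y,a_\varepsilon)\,dy\to\beta\ \text{ as measures in }D.$$

Set $D_*=\{b_1<h<a+1\}$ and $p(y)=(\nabla h(y),-1)$. A *ramp* is a continuous function $\psi$ that equals $0$ on $(-\infty,t_1]$, is affine on $[t_1,t_2]$, and equals $1$ on $[t_2,\infty)$. A pair $(\phi,\psi)$ is *admissible* in a ball $D'\subset D$ if $\phi\in C^1(\overline{D'})\cap W^{2,1}(D')$ and $b_1<\phi+t_1<\phi+t_2<a+1$ on $\overline{D'}$.

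**Proposition 5.1.** There is $\sigma\in L^\infty(D;\mathbb R^m)$ with the following properties.

1. $\operatorname{div}\sigma$ is a Radon measure, and $-(\operatorname{div}\sigma)^a\le G+\beta^a$ almost everywhere in $D_*$.
2. $\int_{\{y\in D_*\}}|S_\varepsilon-S_{p(y)}|\,d\Sigma\to0$, and $\sigma=A(\nabla h)$ almost everywhere in $D_*$.
3. Let $(\phi,\psi)$ be admissible. Put $w=h-\phi$, $\tau=\sigma-A(\nabla\phi)$, $\kappa=\min\{1,|\nabla w|\}$ and $\lambda=|\operatorname{div}\sigma|+\beta$. Then, with $c>0$ depending only on $J$, $W$ and a bound for $|\nabla\phi|$,
$$\operatorname{div}\big(\psi(w)\tau\big)\ge c\,\psi'(w)\,\kappa|\nabla w|+c\,|D^s\psi(w)|-\psi(w)\operatorname{div}A(\nabla\phi)-\lambda .\tag{5.1}$$

*Proof.* Let $\sigma_0$ be a weak-$*$ limit of $\frac14\iiint J\,\xi'S_\varepsilon\,ds\,dt\,d\xi$. Consider a pair that is admissible with $b$ in place of $b_1$, and extend $\phi$ to a Lipschitz function on $\mathbb R^m$. We use (4.7) with $\omega=\psi(h_\varepsilon-\phi)$ and $p=(P,-1)$. As in (4.10),
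$$(S_\varepsilon-S_p)(\omega^+-\omega)\ge-C_{\phi,\psi}\,\varepsilon|\xi|\,\mathbf 1_{\{\omega^+\ne\omega\}} .$$
We have $\omega\to\psi(w)$ in measure, and the indicator tends to zero in measure where $w\notin[t_1,t_2]$. With (2.6) we obtain, for all $P$,
$$-\operatorname{div}\big(\psi(w)(\sigma_0-A(P))\big)\le\psi(w)G+\beta+C_{\phi,\psi}\mathbf 1_{\{t_1\le w\le t_2\}} .\tag{5.2}$$

(1) Choose a ramp $\psi_0$ with $b<t_1<t_2<b_1$ and set $\sigma=\psi_0(h)\sigma_0$. Then (5.2) with $\phi=0$ proves (1). Note that $\sigma=\sigma_0$ on $\{h\ge b_1\}$. Hence (5.2) holds with $\sigma$ in place of $\sigma_0$ for all admissible pairs.

(2) We adapt the truncation method of [8]. Almost every $y_0\in D_*$ has the following properties, with balls centred at $y_0$. It is a Lebesgue point of $\sigma$ and $\nabla h$. We have $\int_{D_r}|G|+\beta(D_r)=O(r^m)$. The tangent affine map $\ell$ of $h$ satisfies $\int_{D_r}|h-\ell|=o(r^{m+1})$.

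Let $p=p(y_0)$, let $\psi$ be the ramp with $t_2=-t_1=r$, and let $\chi$ be a cut-off between $D_r$ and $D_{2r}$. We use (4.7) with
$$\omega=\psi(w_\varepsilon),\qquad w_\varepsilon=h_\varepsilon-\ell+\varepsilon Z_p(s).$$
For small $r$, the conditions $h_\varepsilon\le b$ and $\chi\omega>0$ force $Z_p(s)\ge c/\varepsilon$, and hence $1-s\le C\varepsilon^2$ by (2.2). Thus $\limsup\mathcal R\le Cr^m$.

The second term of (4.7) tends to $\int\psi(h-\ell)(\sigma-A(\nabla\ell))\cdot\nabla\chi$. This is $o(r^{m-1})$, because the factor in front of $\nabla\chi$ differs from a constant by $o(r^m)$ in $L^1(D_{2r})$.

For finite heights we have $S_\varepsilon=\operatorname{sgn}\big(X_p+(w_\varepsilon^+-w_\varepsilon)/\varepsilon\big)$. So the first integrand in (4.7) is nonnegative, and this is also true if a height is infinite. Where $|w_\varepsilon|,|w_\varepsilon^+|\le r$, we have
$$\varepsilon^{-1}(S_\varepsilon-S_p)(\omega^+-\omega)\ge(2r)^{-1}|S_\varepsilon-S_p|\,|X_p| .$$
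Since $|D_r\cap\{|h-\ell|\ge r\}|=o(r^m)$, we conclude that
$$\limsup_{\varepsilon\to0}\int_{\{y\in D_r\}}|S_\varepsilon-S_p|\min\{1,|X_p|\}\,d\Sigma=o(r^m).$$
The weight can be dropped because $X_p\ne0$ almost everywhere. We can replace $p$ by $p(y)$ because $p\mapsto S_p$ is bounded and continuous into $L^1(J\,ds\,dt\,d\xi)$. Every weak-$*$ limit of $y\mapsto\iiint J|S_\varepsilon-S_{p(y)}|$ therefore vanishes almost everywhere in $D_*$. Together with (2.6), this proves (2).

(3) We use the product rule of [11]: if $\tau$ is bounded, $\operatorname{div}\tau$ is a measure and $k\in BV\cap L^\infty$, then $\operatorname{div}(k\tau)$ is a measure with Lebesgue density $k(\operatorname{div}\tau)^a+\tau\cdot\nabla k$. With (2) and (2.7), this gives the absolutely continuous part of (5.1). The singular part of (5.2) yields
$$\big(\operatorname{div}(\psi(w)\tau)\big)^s+\beta^s\ge\big(A(P)-A(\nabla\phi)\big)\cdot D^s\psi(w).$$
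Take the supremum over a countable dense set of $P$. By (2.7) it is at least $c|D^s\psi(w)|$. ∎

The next lemma provides the sharp constant. It involves the measure $\alpha$ of the original sequence, although $G$ was defined through the regularized one.

**Lemma 5.2.** Let $Y\subset\{b_1<h<a\}$ be compact, with $h|_Y$ continuous, and let $\Gamma_Y$ be the graph of $h|_Y$. Then
$$\int_YG\,dy\le\alpha(\Gamma_Y)^{1/2}\Big(\int_Y\|q_{p(y)}'\|_2^2\,dy\Big)^{1/2}.$$

*Proof.* Put $\hat\zeta=\varepsilon|\partial_z\tilde v_\varepsilon|$ and $\zeta=\hat\zeta\,\mathbf 1_{Y\times(b,\infty)}$. These functions are uniformly bounded, and $\int\hat\zeta\,dz\le2\varepsilon$. By (4.2),
$$\int_YG=\lim_{\varepsilon\to0}\varepsilon^{-2}\int g_\varepsilon(v_\varepsilon)\,\zeta .\tag{5.3}$$

*Step 1: Convergence to the profile.* By (4.2), (4.3), Lemma 4.2 and Proposition 5.1(2), we may assume that for almost every $(y,s)\in Y\times I$
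$$h_\varepsilon\to h(y),\qquad g_\varepsilon(v_\varepsilon)(x_\varepsilon)\to0,\qquad\rho_\varepsilon(x_\varepsilon)\to0,\qquad\tilde v_\varepsilon(x_\varepsilon+\varepsilon\,\cdot)\to Q\ \text{ in }L^1(J\,d\xi).$$
Here $Q(\xi)=q_p(Z_p(s)+p\cdot\xi)$ and $p=p(y)$. We have $v_\varepsilon\le\tilde v_\varepsilon$ below the ceiling, and $J_\varepsilon*v_\varepsilon(x_\varepsilon)\to f(s)=\int JQ$. Hence $v_\varepsilon(x_\varepsilon+\varepsilon\,\cdot)\to Q$ in $L^1(J\,d\xi)$ as well.

Both rescaled sequences are uniformly Lipschitz. Any locally uniform limit agrees with $Q$ almost everywhere on $\{J>0\}$, and so has the same gradient almost everywhere on that set. Therefore $J_\varepsilon*\hat\zeta(x_\varepsilon)$ and $-J_\varepsilon*(\varepsilon\partial_zv_\varepsilon)(x_\varepsilon)$ both tend to $f'(s)q_p'(Z_p(s))$.

The envelope touches $v_\varepsilon$ from above at $x_\varepsilon$, so $\zeta(x_\varepsilon)=-\varepsilon\partial_zv_\varepsilon(x_\varepsilon)$ for almost every $(y,s)$. By (4.1), $\zeta(x_\varepsilon)\to q_p'(Z_p(s))$. For every neighbourhood $O$ of $\Gamma_Y$, formula (4.2) now gives
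$$\frac1\varepsilon\int\zeta^2\to\int_Y\|q_p'\|_2^2,\qquad\frac1\varepsilon\int_{O^c}\zeta^2\to0,\qquad\frac1\varepsilon\int\big(f'(v_\varepsilon)\zeta-\mathbf 1_YJ_\varepsilon*\hat\zeta\big)_+\to0 .\tag{5.4}$$

*Step 2: $\zeta$ almost solves the linearized equation.* We have $\varepsilon^{-1}\int f'(v_\varepsilon)\zeta\to2|Y|$, whereas $\varepsilon^{-1}\int\mathbf 1_YJ_\varepsilon*\hat\zeta\le2|Y|$. So the last limit in (5.4) also holds with the absolute value. Further, $\varepsilon^{-1}\int\zeta\to2|Y|$ implies $\|\mathbf 1_Y\hat\zeta-\zeta\|_1=o(\varepsilon)$. Finally,
$$\|\mathbf 1_YJ_\varepsilon*\hat\zeta-J_\varepsilon*(\mathbf 1_Y\hat\zeta)\|_1\le2\varepsilon\int J(\xi)\,|Y\triangle(Y+\varepsilon\xi')|\,d\xi=o(\varepsilon).$$
Since all these functions are bounded, we obtain
$$\|f'(v_\varepsilon)\zeta-J_\varepsilon*\zeta\|_2=o(\varepsilon^{1/2}).\tag{5.5}$$

*Step 3: Return to $u_\varepsilon$.* Let $d=v_\varepsilon-u_\varepsilon$ and $e=f(v_\varepsilon)-f(u_\varepsilon)-f'(v_\varepsilon)d$. Both are $O(\varepsilon^{3/2})$ in $L^2_{\rm loc}(\Omega)$, and
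$$\int\big(g_\varepsilon(v_\varepsilon)-g_\varepsilon(u_\varepsilon)\big)\zeta=\int d\,\big(f'(v_\varepsilon)\zeta-J_\varepsilon*\zeta\big)+\int e\,\zeta .$$
The first integral is $o(\varepsilon^2)$ by (5.5); the tail of $J$ contributes only $O(\varepsilon^3)$.

Let $N=\{|d|>\sqrt\varepsilon\}\cup\{|v_\varepsilon|>1-\sqrt\varepsilon\}$. Outside $N$ we have $|u_\varepsilon|\le1$ and $|e|\le C\sqrt\varepsilon|d|$. By Chebyshev's inequality and (4.2), $\int_N\zeta^2=O(\varepsilon^{3/2})$. So the second integral is $o(\varepsilon^2)$ too.

We may thus replace $v_\varepsilon$ by $u_\varepsilon$ in (5.3). The claim follows from the Cauchy–Schwarz inequality and (5.4), by shrinking $O$ to $\Gamma_Y$. ∎

### 5.2. Second order structure of the limit

**Lemma 5.3 (Rectifiability).** Every set $Y\subset D_*$ of positive measure has a subset of positive measure on which $h$ agrees with a $C^2$ function.

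*Proof.* Choose a density point $y_0$ of $Y$ with tangent affine map $\ell$ and $P=\nabla\ell$, such that
$$\int_{D_r}\Big(\frac{|h-\ell|}r+|\sigma-A(P)|\Big)=o(r^m),\qquad\lambda(D_r)=O(r^m).$$
We claim that for a small $k>0$, independent of $r$, there is $\phi\in W^{2,n}(D_r)\subset C^1(\overline D_r)$ with $|\nabla\phi-P|\le1$, $\phi=\ell$ on $\partial D_r$, and
$$-\operatorname{div}A(\nabla\phi)=\frac kr\,\vartheta,\qquad|\vartheta|\le1,\qquad\vartheta=\operatorname{sgn}(h-\phi)\ \text{ on }\{h\ne\phi\}.$$
Rescale to $r=1$. Map $\bar\phi$ in a small $C^1$ ball around $\ell$ to the solution of
$$-DA(\nabla\bar\phi):D^2\phi=k\tanh\big((h-\bar\phi)/\delta\big),\qquad\phi=\ell\ \text{ on }\partial D_1 .$$
The coefficients are close to the constant matrix $DA(P)$, so $\|\phi-\ell\|_{W^{2,n}}\le Ck$. For small $k$, Schauder's theorem gives a fixed point. Letting $\delta\to0$ proves the claim.

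Test the equation with $\phi-\ell$. Since $\vartheta(\phi-\ell)\le|h-\ell|$, estimate (2.7) gives $\int_{D_r}|\nabla\phi-P|^2=o(r^m)$. Hence $\int_{D_r}|\tau|=o(r^m)$.

Take (5.1) with $t_2=-t_1$, multiply by $2$, subtract $\operatorname{div}\tau\le\lambda+k\vartheta/r$, and let $t_2\to0$. This gives
$$\operatorname{div}\big(\operatorname{sgn}(w)\,\tau\big)\ge\frac kr\mathbf 1_{\{w\ne0\}}-3\lambda .$$
Testing with a cut-off yields $|D_{r/2}\cap\{h\ne\phi\}|=o(r^m)$. For small $r$, the set $Y\cap\{h=\phi\}$ therefore has positive measure. Finally, a $W^{2,n}$ function agrees with a $C^2$ function outside a set of arbitrarily small measure [9]. ∎

**Lemma 5.4 (Locality).** If $\phi\in C^2$, then $(\operatorname{div}\sigma)^a=\operatorname{div}A(\nabla\phi)$ almost everywhere in $D_*\cap\{h=\phi\}$.

*Proof.* Let $y_0$ be a point of this set at which it has density one and $\lambda(D_r)=O(r^m)$. It suffices to show that
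$$\int_{D_r}|\tau|=o(r^{m+1}),\tag{5.6}$$
because testing with cut-offs then gives $(\operatorname{div}\tau)^a=0$ at almost all such points. We use a level set argument in the spirit of [25].

Choose $\bar t>0$ such that all ramps with $|t_1|,|t_2|\le\bar t$ are admissible near $y_0$. Let $N=r^{-1}\int_{D_{2r}}|\tau|+r^m$. For $0\le t<t'\le\bar t$ put $w_{t,t'}=\min\{(|w|-t)_+,t'-t\}$. Testing (5.1) with a cut-off, for the ramps on $[t,t']$ and $[-t',-t]$, gives
$$\int_{D_r\cap\{t<|w|<t'\}}\kappa|\nabla w|+|D^sw_{t,t'}|(D_r)\le CN(t'-t).\tag{5.7}$$

Let $\delta_0=|D_r\cap\{w\ne0\}|=o(r^m)$. If $\delta_0=0$, then $\tau=0$ in $D_r$. Otherwise set $\delta_j=2^{-j}\delta_0$ and
$$l_j=\min\Big\{\bar t,\ \min\big\{t\ge0:|D_r\cap\{|w|>t\}|\le\delta_j\big\}\Big\},\qquad\Delta_j=l_{j+1}-l_j .$$
Since $\kappa^2\le\kappa|\nabla w|$, (5.7) gives
$$K_j:=\int_{D_r\cap\{l_j<|w|<l_{j+1}\}}\kappa\le C(\delta_jN\Delta_j)^{1/2}.$$
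The function $w_{l_j,l_{j+1}}$ vanishes outside a subset of $D_r$ of measure at most $\delta_j\le|D_r|/2$. We use the relative isoperimetric inequality, $|\nabla w|\le\kappa+\kappa|\nabla w|$ and (5.7) to get
$$\tfrac12\delta_j\Delta_j\le\int_{D_r}w_{l_j,l_{j+1}}\le C\delta_j^{1/m}\Big((\delta_jN\Delta_j)^{1/2}+N\Delta_j\Big).$$

Let $j_*\le\infty$ be the first index with $\delta_j^{1-1/m}<C_1N$, where $C_1$ is large. For $j<j_*$ we absorb the last term and obtain
$$\Delta_j\le CN\delta_j^{2/m-1}\le C\delta_j^{1/m},\qquad K_j\le CN\delta_j^{1/m}.$$
In particular, for small $r$ we have $l_j<\bar t$ for all finite $j\le j_*$. The set where $|w|$ exceeds all these levels has measure at most $\delta_{j_*}\le C_1N\delta_0^{1/m}$, with $\delta_\infty=0$. On its complement $|\tau|\le C\kappa$ by (2.7), and $\kappa=0$ almost everywhere on each set $\{|w|=l_j\}$. Summation gives
$$\int_{D_r}|\tau|\le CN\delta_0^{1/m}=o(1)\Big(\int_{D_{2r}}|\tau|+r^{m+1}\Big).$$
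Iterating over dyadic radii shows first that $r^{-m-1}\int_{D_r}|\tau|$ is bounded, and then that (5.6) holds. ∎

### 5.3. Proof of Theorem 4.1

Let $\theta_\alpha$ be the density of $\alpha$ with respect to $\mathcal H^{n-1}$ on $\partial^*E$.

**Claim.** Let $N\subset\partial^*E$ be a Borel set of positive $\mathcal H^{n-1}$-measure, and let $\delta>0$. Then $N$ has a subset of positive measure that lies in a $C^2$ hypersurface, and on which
$$H_\Phi\le\|q_\nu'\|_2\,\theta_\alpha^{1/2}+\delta .$$

*Choice of a cylinder.* After rotating and shrinking $N$, we may assume that it is the graph of a $C^1$ function $\phi_0$ over a compact set $Y$ with $|Y|>0$, and that $\nu$ points downwards on $N$. By slicing [3, Theorem 3.108], we may also assume that for some $\varrho>0$ and all $y\in Y$,
$$\mathbf 1_E(y,z)=\mathbf 1_{\{z<\phi_0(y)\}}\quad\text{for almost all }z\text{ with }|z-\phi_0(y)|<\varrho .\tag{5.8}$$

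Fix $\eta>0$ with $(4+1/\delta)\eta<1$. Let $O_\varrho$ be the part of $\{0<z-\phi_0(y)<\varrho\}$ over a small open neighbourhood of $Y$. Since $\mu(O_\varrho)\to0$ as $\varrho\to0$, we may assume $\mu(O_\varrho)<\eta|Y|$. The projection $\mu'$ of $\mu|_{O_\varrho}$ to $\mathbb R^m$ then has density less than $\eta$ on a subset of $Y$ of positive measure.

By Fubini's theorem and (5.8), this subset contains a density point $y_0$ of $Y$ such that Proposition 4.5 applies at some $(y_0,a_0)\in O_\varrho$. Choose $b<b_1<\phi_0(y_0)$ close to $\phi_0(y_0)$. For small $r$, the ball $D=D_r(y_0)$ satisfies
$$b_1<\phi_0<a_0-r<a_0+r<\phi_0+\varrho\ \text{ on }\overline D,\qquad|D\setminus Y|\le\eta|D|,\qquad\mu'(\overline D)\le\eta|D| .$$
We take $V_\varepsilon$ and $a_\varepsilon$ from Proposition 4.5 and apply Section 5.1 along a subsequence. Then $\beta(D)\le\eta|D|$.

*The limit height meets $N$.* Since $\tilde v_\varepsilon\ge v_\varepsilon$ below the ceiling, (5.8) gives $h\ge\phi_0$ almost everywhere in $Y\cap D$.

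For small $t>0$ let $Y_t=Y\cap D\cap\{h>\phi_0+t\}$. Outside a subset of $Y_t$ of measure $o(1)$, we have $\tilde v_\varepsilon(y,\phi_0+t)>0$, while $v_\varepsilon(y,\cdot)<-1/2$ somewhere in $[\phi_0+t,a_0-r]$. For such $y$, either $V_\varepsilon(y,a_\varepsilon)>0$ or $\int_{\phi_0+t}^{a_0+r}|\partial_zv_\varepsilon|\,dz\ge1/2$. Therefore
$$|Y_t|\le\eta|D|+2\mu'(\overline D)\le3\eta|D| .$$
Also $|\{\beta^a>\delta\}|\le\eta|D|/\delta$. By the choice of $\eta$, the set $Y\cap D\cap\{h=\phi_0,\ \beta^a\le\delta\}$ has positive measure. It is contained in $D_*$.

*Proof of the claim.* By Lemma 5.3, this set has a compact subset $Y'$ of positive measure on which $h=\phi$ for some $\phi\in C^2$. Lemma 5.4 and Proposition 5.1(1) give, almost everywhere in $Y'$,
$$H_\Phi=-\operatorname{div}A(\nabla\phi)=-(\operatorname{div}\sigma)^a\le G+\delta .$$
Apply Lemma 5.2 to the intersections of $Y'$ with small closed balls, and differentiate. The area element of the graph is $|p|$, and $\|q_p'\|_2^2=\|q_\nu'\|_2^2/|p|$ for $\nu=p/|p|$. Hence $G\le\|q_\nu'\|_2\,\theta_\alpha^{1/2}$ almost everywhere in $Y'$, which proves the claim.

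*Conclusion.* By exhaustion, the claim shows that $\partial^*E$ is $C^2$-rectifiable. Applied to the set where its inequality fails, it shows that $H_\Phi\le\|q_\nu'\|_2\,\theta_\alpha^{1/2}$ almost everywhere.

Now replace $u_\varepsilon$, $W$ and $E$ by $-u_\varepsilon$, $W(-\,\cdot)$ and $\Omega\setminus E$. This preserves $\Phi$, $\|q_\nu'\|_2$ and $\alpha$, and it reverses the sign of $H_\Phi$. Thus $H_\Phi^2\le\|q_\nu'\|_2^2\,\theta_\alpha$, and
$$\mathcal W(E)\le\alpha(\Omega)\le\liminf_{\varepsilon\to0}\varepsilon^{-3}\int_\Omega g_\varepsilon(u_\varepsilon)^2 .$$
This proves Theorem 4.1, and with it Theorem 3.2. ∎

## 6. The gradient-free and the classical approximation

Both applications use the following consequence of Caccioppoli's inequality. For fixed $\kappa>0$, solutions of $w=\kappa\varepsilon^2\Delta w$ that are bounded in $L^2$ are $O(\varepsilon^k)$ in $L^2_{\rm loc}$ for every $k$.

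Let $\mathscr A_\varepsilon=(\mathrm{Id}-\varepsilon^2\Delta)^{-1}$, with Neumann conditions on $\partial\Omega$. Let $J$ be the kernel of $(\mathrm{Id}-\Delta)^{-1}$ on $\mathbb R^n$. It is radial, so $\Phi(p)=c_0|p|$, and $q=q_\nu$ does not depend on the unit vector $\nu$. Our $W$ is half the potential of [12].

**Corollary 6.1.** If $u_\varepsilon\to2\mathbf 1_E-1$ in $L^1(\Omega)$ and $\int_\Omega W(u_\varepsilon)\le C\varepsilon$, then
$$\frac{c_0^2}{\|q'\|_2^2}\int_{\partial^*E}H^2\,d\mathcal H^{n-1}\le\liminf_{\varepsilon\to0}\frac1{\varepsilon^3}\int_\Omega\big(f(u_\varepsilon)-\mathscr A_\varepsilon u_\varepsilon\big)^2$$
whenever the right-hand side is finite. In that case $\partial^*E$ is $C^2$-rectifiable.

The constant is the one in the Γ-limsup estimate of [12].

*Proof.* Pass to a subsequence that realizes the liminf. The operator $\mathscr A_\varepsilon$ is a contraction on $L^2$ and on $L^\infty$, so $\langle u-\mathscr A_\varepsilon u,u-Tu\rangle\ge0$. As in Section 4.1, this gives $\|u_\varepsilon-Tu_\varepsilon\|_2\le C\varepsilon^{3/2}$. Extend $u_\varepsilon$ by zero. Then $\mathscr A_\varepsilon u_\varepsilon-J_\varepsilon*u_\varepsilon=O(\varepsilon^2)$ in $L^2_{\rm loc}(\Omega)$, and Theorem 4.1 applies on subdomains. ∎

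We finally recover the lower bound of [15, 22] for (1.1). Let $W_*(t)=\frac14(1-t^2)^2$, $q_*(z)=\tanh(z/\sqrt2)$ and $c_*=\|q_*'\|_2^2$.

**Corollary 6.2.** Let $w_\varepsilon\in H^2_{\rm loc}(\Omega)$ converge to $2\mathbf 1_E-1$ in $L^1(\Omega)$, and put $g^*_\varepsilon=-\varepsilon^2\Delta w_\varepsilon+W_*'(w_\varepsilon)$. Assume that
$$\int_\Omega\Big(\varepsilon|\nabla w_\varepsilon|^2+\varepsilon^{-1}W_*(w_\varepsilon)+\varepsilon^{-3}(g_\varepsilon^*)^2\Big)\le C .$$
Then $\partial^*E$ is $C^2$-rectifiable and $c_*\int_{\partial^*E}H^2\le\liminf\varepsilon^{-3}\int_\Omega(g^*_\varepsilon)^2$.

*Proof.* We drop the index $\varepsilon$. The function $e=W_*'(w)\mathbf 1_{\{|w|>1\}}$ is nondecreasing in $w$. For a cut-off $\chi$, testing with truncations of $e$ gives
$$\int\chi^2g^*e\ge\int\chi^2e^2+\varepsilon^2\int e\,\nabla\chi^2\cdot\nabla w .$$
The last term is at most $C\varepsilon^{3/2}\|\chi e\|_2$ in absolute value, so $e=O(\varepsilon^{3/2})$ in $L^2_{\rm loc}$. That term also equals $-\varepsilon^2\int_{\{|w|>1\}}W_*(w)\Delta\chi^2$, which is $O(\varepsilon^5)$ since $W_*(w)\le e^2$ on $\{|w|>1\}$. Hence
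$$\int\chi^2(g^*-e)^2\le\int\chi^2(g^*)^2+o(\varepsilon^3).\tag{6.1}$$

For $0<\kappa<1/2$ set $F(t)=t-\kappa W_*'(Tt)$ and $f=F^{-1}$. On $[-1,1]$, this $f$ belongs to the potential defined by $W(F(t))=\kappa W_*(t)(1-2\kappa t^2)$, which has an extension satisfying Assumption 1.2. Let $J$ be the kernel of $(\mathrm{Id}-\kappa\Delta)^{-1}$. The optimal profile is $q=q_*-\kappa q_*''$, and its energy is $\kappa c_*$.

For $\Omega'\Subset\Omega$ put $u=F(w)\mathbf 1_{\Omega'}$. Then $|u-Tu|\le|e|\mathbf 1_{\Omega'}$, and $w-\kappa\varepsilon^2\Delta w=u+\kappa(g^*-e)$ in $\Omega'$. It follows that
$$g_\varepsilon(u)=\kappa J_\varepsilon*\big((g^*-e)\mathbf 1_{\Omega'}\big)+O(\varepsilon^2)\quad\text{in }L^2_{\rm loc}(\Omega').$$
Theorem 4.1 and (6.1) give the assertion with the constant $c_*^2/\|q'\|_2^2$. This constant tends to $c_*$ as $\kappa\to0$. ∎

## Appendix A. Two auxiliary lemmas

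**Lemma A.1 (Absorption).** Let $K\ge0$ satisfy $\int K<1$ and $\int K|\xi|^2<\infty$. Let $O'\Subset O$ be bounded open sets. If the functions $w_\varepsilon\ge0$ are uniformly bounded on $\mathbb R^n$ and $w_\varepsilon\le K_\varepsilon*w_\varepsilon+r_\varepsilon$ in $O$, then
$$\|w_\varepsilon\|_{L^k(O')}\le C(K)\|r_\varepsilon\|_{L^k(O)}+O(\varepsilon^2),\qquad k=1,2 .$$

*Proof.* The inequality holds on all of $\mathbb R^n$ with $\tilde r=|r_\varepsilon|\mathbf 1_O+C\mathbf 1_{O^c}$ in place of $r_\varepsilon$. Iteration gives $w_\varepsilon\le\tilde r+\tilde K_\varepsilon*\tilde r$, where $\tilde K=\sum_{j\ge1}K^{*j}$. The second moment of $K^{*j}$ is at most $Cj^2\|K\|_1^{j-1}$, so that of $\tilde K$ is finite. Hence $\tilde K_\varepsilon*\mathbf 1_{O^c}=O(\varepsilon^2)$ in $O'$. ∎

**Lemma A.2 (Sets with small shadows).** Let $K\subset\mathbb R^n$ be compact, and let $\pi_e$ be the projection onto $e^\perp$. Assume that for every unit vector $e$ there is a compactly supported Lipschitz function $\zeta$ on $e^\perp$ with $\zeta\ge1$ on $\pi_eK$ and $\int|\nabla\zeta|\le\eta$. If $n\ge3$, then $K$ is covered by finitely many open balls whose radii satisfy
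$$\sum r_i^{n-1}\le C(n)\,\eta^{\frac{n-1}{n-2}} .$$
If $n=2$ and $\eta<2$, then $K$ is empty.

*Proof.* The case $n=2$ is clear. For $n\ge3$ we use Kaufman's averaging argument for projections [20, Chapter 9].

By Frostman's lemma [20, Theorem 8.8], $K$ carries a measure $\lambda$ with $\lambda(B_r)\le r^{n-1}$ for all balls, whose mass $M$ is at least $c\,\mathcal H^{n-1}_\infty(K)$. We may assume $M>0$. From $\lambda(B_r)\le\min\{r^{n-1},M\}$ we get
$$\int|x-x'|^{2-n}d\lambda(x')\le CM^{1/(n-1)} .$$
The average of $|\pi_ex|^{2-n}$ over $e$ equals $C|x|^{2-n}$. So there are a direction $e$ and a set $K'\subset K$ with $\lambda(K')\ge M/2$ such that
$$\int|\pi_e(x-x')|^{2-n}d\lambda(x')\le CM^{1/(n-1)}\quad\text{for }x\in K' .$$
Every ball $D_r\subset e^\perp$ that meets $\pi_eK'$ thus satisfies $\lambda(\pi_e^{-1}D_r)\le Cr^{n-2}M^{1/(n-1)}$.

The boxing inequality [16] states that a bounded open set $U\subset\mathbb R^m$ is covered by balls with $\sum r_i^{m-1}\le C\mathcal H^{m-1}(\partial U)$. Applied to a superlevel set of $\zeta$ chosen by the coarea formula, it covers $\pi_eK$ by balls with $\sum r_i^{n-2}\le C\eta$. Therefore $M\le C\eta M^{1/(n-1)}$, which gives the claim. ∎

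## References

1. G. Alberti, G. Bellettini, A nonlocal anisotropic model for phase transitions. Part I: the optimal profile problem. *Math. Ann.* 310 (1998).
2. G. Alberti, G. Bellettini, A non-local anisotropic model for phase transitions: asymptotic behaviour of rescaled energies. *European J. Appl. Math.* 9 (1998).
3. L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*. Oxford, 2000.
4. S. Amstutz, N. Van Goethem, Topology optimization methods with gradient-free perimeter approximation. *Interfaces Free Bound.* 14 (2012).
5. P. Bates, P. Fife, X. Ren, X. Wang, Traveling waves in a convolution model for phase transitions. *Arch. Ration. Mech. Anal.* 138 (1997).
6. G. Bellettini, P. Buttà, E. Presutti, Sharp interface limits for non-local anisotropic interactions. *Arch. Ration. Mech. Anal.* 159 (2001).
7. G. Bellettini, M. Paolini, Approssimazione variazionale di funzionali con curvatura. *Seminario di Analisi Matematica*, Univ. Bologna, 1993.
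8. L. Boccardo, F. Murat, Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations. *Nonlinear Anal.* 19 (1992).
9. A. P. Calderón, A. Zygmund, Local properties of solutions of elliptic partial differential equations. *Studia Math.* 20 (1961).
10. H. Chan, M. Freguglia, M. Inversi, Γ-limsup estimate for a nonlocal approximation of the Willmore functional. arXiv:2407.06102.
11. G.-Q. Chen, H. Frid, Divergence-measure fields and hyperbolic conservation laws. *Arch. Ration. Mech. Anal.* 147 (1999).
12. N. Dabrock, S. Knüttel, M. Röger, "Gradient-free" diffuse approximations of the Willmore functional and Willmore flow. arXiv:2210.06191.
13. E. De Giorgi, Some remarks on Γ-convergence and least squares method. In *Composite Media and Homogenization Theory*, Birkhäuser, 1991.
14. G. De Philippis, A. Pigati, Michael–Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds. arXiv:2601.10647.
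15. M. Freguglia, M. Inversi, Diffuse approximation of the Willmore energy via the Allen–Cahn first variation. arXiv:2612.31321.
16. W. Gustin, Boxing inequalities. *J. Math. Mech.* 9 (1960).
17. M. Katsoulakis, P. Souganidis, Stochastic Ising models and anisotropic front propagation. *J. Stat. Phys.* 87 (1997).
18. S. Knüttel, *New diffuse approximations of the Willmore energy, the mean curvature flow, and the Willmore flow*. Dissertation, TU Dortmund, 2023.
19. S. Kolasiński, M. Santilli, Perpendicularity and locality for codimension-one varifolds with bounded anisotropic mean curvature. arXiv:2603.21983.
20. P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*. Cambridge, 1995.
21. U. Menne, Second order rectifiability of integral varifolds of locally bounded first variation. *J. Geom. Anal.* 23 (2013).
22. M. Röger, R. Schätzle, On a modified conjecture of De Giorgi. *Math. Z.* 254 (2006).
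23. R. Schätzle, Quadratic tilt-excess decay and strong maximum principle for varifolds. *Ann. Sc. Norm. Super. Pisa* (5) 3 (2004).
24. R. Schätzle, Lower semicontinuity of the Willmore functional for currents. *J. Differential Geom.* 81 (2009).
25. G. Talenti, Elliptic equations and rearrangements. *Ann. Sc. Norm. Super. Pisa* (4) 3 (1976).
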